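\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem*{invthm}{Inversion theorem}
\newtheorem*{rankthm}{Rank theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\pitem}[1]{\par\smallskip\noindent\textup{(#1)}\enspace}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\Griff}{Griff}
\DeclareMathOperator{\pr}{pr}

\begin{document}

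\title[Jacobi inversion and Griffiths groups]
{Jacobi inversion for algebraic cycles\\ and Griffiths groups of infinite rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an approximate Jacobi inversion theorem for algebraic cycles. Their Abel--Jacobi invariants are dense in the intermediate Jacobian of every complex projective threefold of Kodaira dimension at most one, with the possible exception of isotrivial K3 and abelian fibrations of Kodaira dimension one. We also consider threefolds fibred over a curve by surfaces of geometric genus one with non-constant periods. If such a threefold carries a non-zero holomorphic $3$--form, then its Griffiths group has infinite rank. The corresponding statement holds for all fibre powers. No genericity or modularity is assumed, so the results apply to varieties over $\overline{\Q}$.
\end{abstract}

\maketitle
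\tableofcontents

\section{Introduction}

This paper takes up the inversion theorem of Dupont and Kamber \cite{DK} and asks how much of it survives when the cycles are required to be algebraic. Their theorem says that every point in the Jacobi torus of a compact oriented Riemannian manifold is the Abel--Jacobi invariant of a smooth cycle. For $2$--cycles on a complex projective threefold $X$, this torus is the intermediate Jacobian $J(X)$ of Griffiths. The same assertion for algebraic cycles is false as soon as $p_g(X)>0$ (see Section \ref{s2}).

Two questions remain. The first is whether algebraic cycles come arbitrarily close to every point of $J(X)$. The second is how many independent cycles there are, as measured by the rank of the \emph{Griffiths group} $\Griff_m(X)$ of homologically trivial algebraic $m$--cycles modulo algebraic equivalence. We answer both for classes of varieties defined without any genericity assumption.

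In Section \ref{s4} we consider the cycles that appear on a moving surface when its Picard number jumps, and show that their invariants are equidistributed. This leads to Theorem \ref{inversion}. A family of surfaces with $p_g=1$ is said to have \emph{non-constant periods} if the line $H^{2,0}$ is not locally constant. For K3 or abelian surfaces this means that the family is not isotrivial.

\begin{invthm}
Let $X$ be a smooth complex projective threefold.
\pitem{1} Suppose that $\kappa(X)\le0$, or that $X$ is fibred over a curve by surfaces with $p_g=0$, or by surfaces with $p_g=1$ and non-constant periods. Then the Abel--Jacobi invariants of algebraic cycles are dense in $J(X)$.
\pitem{2} Suppose that $\kappa(X)=0$ and $p_g(X)=1$, and fix a K\"ahler metric. A harmonic $3$--gerbe is a limit of Abel gerbes of algebraic cycles if and only if its curvature has type $(2,2)$.
\end{invthm}

Part (1) includes all Calabi--Yau threefolds, rigid or not, and all abelian threefolds. Density statements for the Abel--Jacobi image were studied earlier by Chen--Lewis \cite{CL}. Zhao \cite{Zhao} obtained an inversion theorem by allowing non-algebraic vanishing cycles (see also \cite{Zhang}). Our proof uses Green's density criterion, whose hypothesis was verified for trivial canonical bundle by Voisin \cite{V06} and Totaro \cite{To}. Its monodromy step is close to Schnell's theorem on the tube mapping \cite{Schn}.

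Density says nothing about rank, since a torsion subgroup can be dense. In Section \ref{s5} we therefore prove a $p$--adic form of the necessity half of Abel's theorem. In Section \ref{s6} we apply it to a tower of cycles indexed by the $p$--power roots of unity. After some examples, we obtain our main result, Theorem \ref{rank}.

\begin{rankthm}
Let $\mathcal S\to B^\circ$ be a smooth projective family of surfaces with $p_g=1$ and non-constant periods, over a dense open subset of a smooth complex projective curve $B$. Let $m\ge1$, and let $X\to B$ be a smooth projective compactification of the $m$--fold fibre power of $\mathcal S$. If $p_g(X)>0$, then
\[
\dim_\Q \Griff_m(X)\otimes\Q=\infty .
\]
In particular, the Griffiths group has infinite rank for every threefold with $\kappa=1$ and $p_g>0$ whose Iitaka fibration is not birationally isotrivial.
\end{rankthm}

Infinite rank was proved by Clemens \cite{Cl} for the very general quintic, by Nori \cite{No} for the very general abelian threefold, and by Voisin \cite{V00} for very general non-rigid Calabi--Yau threefolds. For varieties over $\overline\Q$ the closest results concern Kuga--Sato varieties over modular and Shimura curves. They are due to Schoen \cite{Scho}, Besser \cite{Be}, Burungale \cite{Bu} and Lilienfeldt \cite{Li}, and they rest on the theory of complex multiplication. See also Shnidman--Sweeting \cite{SS} for cubes of certain elliptic curves. In the Rank theorem the base curve is arbitrary, and the fibres that carry the cycles need not have complex multiplication.

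Two ideas are borrowed from the modular case \cite{BDP,CH}. One is to compute $p$--adic Abel--Jacobi invariants by integration on an ordinary residue disc. The other is to read the result as a measure on $\Z_p$ by means of the Serre--Tate coordinate. The description of the Picard jumping locus by $p$--adic power series was used by Maulik--Poonen \cite{MP}. What replaces the theory of modular forms here is a monodromy argument, Lemma \ref{monodromy}.

We do not treat isotrivial fibrations of Kodaira dimension one. Nor do we claim that the \emph{complex} Abel--Jacobi invariants have infinite rank, since independence is detected $p$--adically. The published results that we use are collected in Section \ref{s3}.

\section{Jacobi inversion on Riemann surfaces and on threefolds}\label{s2}

On a compact Riemann surface, Jacobi's theorem says that every homomorphism from the harmonic $1$--forms with integral periods to $\R/\Z$ has the form $\theta\mapsto\int_\Gamma\theta$, where $\partial\Gamma$ is a divisor. Here every $0$--cycle is algebraic.

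Now let $X$ be a smooth complex projective threefold with a K\"ahler metric. Let $\mathcal H^3(X,\Z)\subset H^3(X,\R)$ be the lattice of harmonic forms with integral periods. Put
\[
J(X)=\operatorname{Hom}(\mathcal H^3(X,\Z),\R/\Z),\qquad
\AJ(\partial\Gamma)(\chi)=\int_\Gamma\chi \bmod\Z .
\]
Let $A(X)\subset J(X)$ be the group of invariants of homologically trivial algebraic $1$--cycles. It is dense if and only if no non-zero character $\chi\in\mathcal H^3(X,\Z)$ kills it.

Let $H^3_\tr\subset H^3(X,\R)$ consist of the classes that vanish on every smooth projective surface $D$ mapping to $X$. The invariants of the cycles algebraically equivalent to zero form a subtorus $J_\alg$, the sum of the images of the tori $\operatorname{Pic}^0(D)$. The characters of $J(X)/J_\alg$ are the integral classes in $H^3_\tr$. Since $\Griff_1(X)$ is countable, so is $A(X)/J_\alg$. If $p_g(X)>0$, then $H^3_\tr\ne0$, and hence $A(X)\ne J(X)$.

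\begin{lemma}\label{basic}
\pitem{1} A class in $H^3_\tr$ that vanishes on a non-empty Zariski open set is zero.
\pitem{2} Let $X'\dashrightarrow X$ be a dominant rational map of smooth projective threefolds. If $A(X')$ is dense, then so is $A(X)$.
\end{lemma}

\begin{proof}
(1) Let $N$ be the sum of the Gysin images of the groups $H^1(D,\R)$, so that $H^3_\tr=N^\perp$. A class vanishing on an open set lies in $N$ by \cite[III, 8.2.8]{DeH}. For a hyperplane class $\eta$ we have $\eta H^1(X)\subset N$. Thus $N$ is the orthogonal sum of $\eta H^1(X)$ and a sub-Hodge structure of the primitive cohomology. On each summand the cup product is a polarization up to sign. Hence $N\cap N^\perp=0$.

(2) Let $\mu\colon X''\to X$ be a surjective morphism of smooth projective threefolds. If $\chi$ kills $A(X)$, then $\mu^*\chi$ kills $A(X'')$. So density descends along $\mu$.

It remains to see that density ascends when $\mu$ is birational. Suppose that $A(X)$ is dense and that $\chi$ kills $A(X'')$. Then $\mu_*\chi$ kills $A(X)$, so it is zero. Thus $\chi$ vanishes on an open set. It also lies in $H^3_\tr$, and so $\chi=0$ by (1).
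\end{proof}

\section{Review of Noether--Lefschetz loci and $p$--adic periods}\label{s3}

\subsection{Green's criterion}
Let $U$ be a smooth connected variety, and let $S_s\subset X$, $s\in U$, be a smooth projective family of surfaces in the threefold $X$. Put
\[
V_s=\ker\bigl(H_2(S_s,\R)\to H_2(X,\R)\bigr)\subset H^2(S_s,\R),
\]
and let $V_s^{1,1}$ denote its real classes of type $(1,1)$. We shall use the following condition.

\pitem{A} For some $s$ and some $\lambda\in V_s^{1,1}$, the infinitesimal variation $\overline\nabla\lambda\colon T_sU\to V_s^{0,2}$ is surjective.
\smallskip

On a contractible neighbourhood of $s$, identify all the $V_{s'}$ with one space $V$. Let $\mathcal V$ be the total space of the real-analytic bundle $V^{1,1}$ there. Green's criterion says that under (A) the projection $\pr\colon\mathcal V\to V$ is a submersion at $(s,\lambda)$; see \cite[\S5.3.4]{Vbook} or the proof of \cite[Corollary 5.1]{To}. The criterion holds for any polarized variation of weight two.

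\begin{theorem}[{Totaro \cite[Theorem 4.1 and the proof of Proposition 5.3]{To}}]\label{totaro}
\pitem{1} Let $Y$ be a terminal projective threefold with trivial canonical bundle. Let $S$ be a general member of a sufficiently high multiple of a very ample linear system. For a general $(1,1)$--class $\lambda$ in the kernel of $H_2(S)\to H_2(Y)$, the map $\overline\nabla\lambda$ sends the tangent space of the linear system onto the $(0,2)$--part of this kernel.
\pitem{2} The integral Hodge conjecture holds for smooth projective threefolds with $\kappa=0$ and $p_g=1$.
\end{theorem}

\subsection{$p$--adic periods}
Let $L$ be a finite extension of $\Q_p$ with residue field $k$. For a morphism $Y\to X$ we write $H^*(X,Y)$ for the relative cohomology, defined by the mapping cone.

\pitem{P1} \emph{Comparison.} The $p$--adic \'etale cohomology of a smooth projective $L$--variety is a de Rham representation, and its associated filtered space is functorially the de Rham cohomology. For a morphism $Y\to X$ of smooth projective $\mathcal O_L$--schemes, $H^n(X_{\bar L},Y_{\bar L};\Q_p)$ is crystalline. Its Frobenius module is the rational crystalline cohomology of $(X_k,Y_k)$. The filtration comes from $H^n_\dR(X_L,Y_L)$ through the Berthelot--Ogus isomorphism. These identifications respect the long exact sequence, products and cycle classes. This is the comparison theorem \cite{Fa}, in its functorial form on complexes \cite{Bei,DN}.

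\pitem{P2} \emph{Tubes and weights.} The rational crystalline cohomology of a smooth projective $k$--variety is its rigid cohomology. It is computed by the de Rham complex of the tube in any smooth ambient formal scheme. For a lifting, this gives the Berthelot--Ogus isomorphism \cite{Ber,BO}. The Frobenius eigenvalues in degree $j$ have weight $j$ \cite{KM}.

\pitem{P3} \emph{Lifting.} Let $S$ be smooth and projective over $\mathcal O_L$. If the crystalline Chern class of a line bundle on $S_k$ lies in $F^1H^2_\dR(S_L)$, then some $p^j$--th power of the bundle lifts to $S$ \cite[Theorem 3.8]{BO}.

\pitem{P4} \emph{The Abel--Jacobi class.} Let $X$ be smooth and projective over $L$. A homologically trivial $m$--cycle $z$ has a class
\[
\AJ_p(z)\in H^1\bigl(L,H^{2m+1}(X_{\bar L},\Q_p)^\vee(-m)\bigr),
\]
which is functorial for correspondences. Suppose that $z$ lies on a smooth closed subvariety $Y$, and that $H\subset H^{2m+1}(X_{\bar L},\Q_p)$ is a subrepresentation vanishing on $Y$. Pull back the sequence of the pair $(X,Y)$ to $H$, and push it out along $\int_z\colon H^{2m}(Y_{\bar L})\to\Q_p(-m)$. Up to sign, the resulting extension represents the image of $\AJ_p(z)$ in $H^1(L,H^\vee(-m))$. This is the Poincar\'e dual of \cite[Lemma 9.4]{Ja}.

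\section{Noether--Lefschetz cycles and the Inversion theorem}\label{s4}

\subsection{The period of a vanishing class}
We keep the family $S_s\subset X$ of Section \ref{s3}. Put $M_s=H^3(X,S_s;\R)$. There is an exact sequence of variations of mixed Hodge structure
\begin{equation}\label{pair}
0\to V_s^*\to M_s\to H^3(X,\R)\to H^3(S_s,\R),
\end{equation}
in which $V_s^*=H^2(S_s,\R)/H^2(X,\R)$ has weight two. Define
\[
R_s=\{x+\bar x\mid x\in F^2M_{s,\CC}\}\subset M_s .
\]

\begin{lemma}\label{R}
\pitem{1} The spaces $R_s$ form a real-analytic subbundle of $M$.
\pitem{2} The intersection $R_s\cap V_s^*$ is the annihilator of $V_s^{1,1}$.
\pitem{3} Every $\chi\in H^3_\tr$ has a lift $\hat\chi_s\in R_s$. If $\partial\Gamma$ is an algebraic cycle on $S_s$, then $\ip{\hat\chi_s,\Gamma}$ is the integral over $\Gamma$ of the harmonic form $\chi$.
\end{lemma}

\begin{proof}
We have $F^2\cap\overline{F^2}=0$ in weights two and three, and hence in $M_{s,\CC}$. This gives (1). If $x+\bar x$ maps to zero in $H^3(X)$, then so does $x$, and then $x\in F^2V^*_{s,\CC}$. This gives (2).

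For (3), write the harmonic form as $\chi=\theta+\bar\theta$, with $\theta$ of type $(3,0)+(2,1)$. The restriction of $\theta$ to $S_s$ is exact. By strictness it equals $d\beta$ with $\beta$ of type $(2,0)$. The pair $(\theta,\beta)$ defines $x\in F^2M_{s,\CC}$, and
\[
\ip{x,\Gamma}=\int_\Gamma\theta-\int_{\partial\Gamma}\beta=\int_\Gamma\theta .
\]
Take $\hat\chi_s=x+\bar x$. By (2), any other lift in $R_s$ has the same value on $\Gamma$.
\end{proof}

Assume (A), and work over a contractible neighbourhood as above. Choose classes in $H_3(X,S_s;\Z)$ whose boundaries form a basis of $V$. These boundaries span a lattice $\Lambda$, and we obtain a linear map $\lambda\mapsto\Gamma_\lambda$ from $V$ to $H_3(X,S_s;\R)$ with $\partial\Gamma_\lambda=\lambda$. For an integral class $\chi\in H^3_\tr$, put
\[
\psi_\chi(s,\lambda)=\ip{\hat\chi_s,\Gamma_\lambda},\qquad (s,\lambda)\in\mathcal V .
\]
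By Lemma \ref{R} this is a well-defined real-analytic function, linear in $\lambda$. If $\lambda\in\Lambda$, then $\lambda$ is the class of a divisor $z$ on $S_s$ by the Lefschetz theorem. This divisor bounds in $X$, and
\begin{equation}\label{value}
\AJ(z)(\chi)=\psi_\chi(s,\lambda)\bmod\Z .
\end{equation}

Choose an open set $\mathcal V_0\subset\mathcal V$ on which $\pr$ is a submersion with connected fibres onto a ball $P\subset V$. On a fibre over a rational point, $\psi_\chi$ takes only countably many values, by \eqref{value} and the countability of $A(X)/J_\alg$. It is therefore constant on that fibre, and by continuity on every fibre. Thus
\[
\psi_\chi=\Psi_\chi\circ\pr\quad\text{on }\mathcal V_0
\]
for a real-analytic function $\Psi_\chi$ on $P$.

For an integer $k\geq1$ and $\lambda\in\Lambda\cap kP$, choose $s$ with $(s,\lambda/k)\in\mathcal V_0$, and a divisor $z_{k,\lambda}$ of class $\lambda$ on $S_s$. Then
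\begin{equation}\label{scaled}
\AJ(z_{k,\lambda})(\chi)=k\,\Psi_\chi(\lambda/k)\bmod\Z .
\end{equation}

\subsection{Equidistribution}
We need a second condition on the family.

\pitem{B} The base $U$ contains a smooth affine curve $B^\circ$, over which the total space $X^\circ$ of the family maps birationally to $X$. Moreover, either $B^\circ$ is rational, or all holomorphic $2$--forms of $X$ vanish on the surfaces $S_s$.

\begin{theorem}\label{equi}
Under \textup{(A)} and \textup{(B)}, the points $\AJ(z_{k,\lambda})$, $\lambda\in\Lambda\cap kP$, become equidistributed in $J(X)/J_\alg$ as $k\to\infty$. In particular, $A(X)$ is dense in $J(X)$.
\end{theorem}

\begin{proof}
Let $\chi\in H^3_\tr$ be integral and non-zero. We first show that $\Psi_\chi$ is not affine.

Suppose that it is. Then it is linear, because $\psi_\chi$ is homogeneous in $\lambda$. By \eqref{pair} there is a flat local section $a$ of $M$ which lifts $\chi$ and satisfies $\Psi_\chi(\lambda)=\ip{a,\Gamma_\lambda}$. For $s$ in an open set, $\hat\chi_s-a\in V_s^*$ annihilates $V_s^{1,1}$. Hence $a\in R_s$ by Lemma \ref{R}(2). By analytic continuation, $a$ lies in $R$ on the whole universal cover of $U$.

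For a monodromy transformation $\gamma$, the difference $\gamma a-a$ is therefore a flat section of $V^*\cap R$. It annihilates every $V_s^{1,1}$, hence the open set $P$, and so it is zero. Thus $a$ is invariant under monodromy.

Since $B^\circ$ has the homotopy type of a graph, $a$ comes from a class in $H^3(X\times B^\circ,X^\circ)$. The image of that class in $H^3(X\times B^\circ)$ vanishes on $X^\circ$. The K\"unneth formula then gives
\begin{equation}\label{kunneth}
\chi|_{X^\circ}=\sum_i\beta_i\cup\alpha_i,\qquad
\beta_i\in H^2(X,\R),\quad \alpha_i\in H^1(B^\circ,\R).
\end{equation}
If $B^\circ$ is rational, the two sides lie in pure sub-Hodge structures of weights three and four, so both vanish.

In the other case of (B), the image of $H^2(X)$ in $H^2(S_s)$ has type $(1,1)$. So $H^2(X,\R)$ is spanned by divisor classes and by classes vanishing on the fibres. The former vanish on a Zariski open set. For the latter, $\beta_i\cup\alpha_i$ lies in the second step of the Leray filtration, which is zero.

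In both cases $\chi$ vanishes on a Zariski open set, contrary to Lemma \ref{basic}(1). So $\Psi_\chi$ is not affine.

Choose $v\in\Lambda$ such that $\partial_v\Psi_\chi$ is not constant. The set $\Sigma\subset P$ on which it takes integer values is closed and has measure zero. Put $\mathbf e(x)=e^{2\pi ix}$. A smooth function $\phi$ with compact support in $P\setminus\Sigma$ can be written as $\phi=(\mathbf e(\partial_v\Psi_\chi)-1)\phi_1$, with $\phi_1$ of the same kind. The function $c_k(\lambda)=\phi_1(\lambda/k)\,\mathbf e(k\Psi_\chi(\lambda/k))$ satisfies
\[
c_k(\lambda+v)-c_k(\lambda)=\phi(\lambda/k)\,\mathbf e\bigl(k\Psi_\chi(\lambda/k)\bigr)+O(1/k).
\]
Summing over $\Lambda$, we find
\[
\sum_\lambda\phi(\lambda/k)\,\mathbf e\bigl(k\Psi_\chi(\lambda/k)\bigr)=O(k^{\dim V-1}).
\]
We may take $0\le\phi\le1$ with $\int_P(1-\phi)$ arbitrarily small. So the average of $\mathbf e(k\Psi_\chi(\lambda/k))$ over $\Lambda\cap kP$ tends to zero. By \eqref{scaled}, this is Weyl's criterion. The last assertion follows since $J_\alg\subset A(X)$.
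\end{proof}

\begin{theorem}[Inversion theorem]\label{inversion}
Let $X$ be a smooth complex projective threefold.
\pitem{1} The group $A(X)$ is dense in $J(X)$ if $\kappa(X)\le0$. It is also dense if $X$ is fibred over a curve by surfaces with $p_g=0$, or by surfaces with $p_g=1$ and non-constant periods.
\pitem{2} If $\kappa(X)=0$ and $p_g(X)=1$, then the closure of the group of Abel gerbes of algebraic $1$--cycles consists of the harmonic gerbes with curvature of type $(2,2)$.
\end{theorem}

\begin{proof}
Consider first a fibration, and let $U$ be an affine curve of smooth fibres. If the fibres have $p_g=0$, then (A) and (B) are trivially satisfied.

Suppose that $p_g=1$ and the periods are not constant. A holomorphic $2$--form on $X$ restricts to a flat section of $H^{2,0}(S_s)$, which must be zero. This gives (B), and shows that a local generator $\Omega$ of $H^{2,0}$ lies in $V_\CC$. At a general point, $\nabla\Omega\in F^1$ is not in $F^2$. Hence $\ip{\lambda,\nabla\Omega}\ne0$ for some $\lambda\in V_s^{1,1}$, which is (A). So Theorem \ref{equi} applies.

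If $\kappa(X)=-\infty$, then $X$ is uniruled. It is dominated by a product $S\times\PP^1$, for which $H^3_\tr=0$, and Lemma \ref{basic}(2) applies.

Let $\kappa(X)=0$. By the minimal model and abundance theorems for threefolds, $X$ has a terminal model with torsion canonical class. Its index one cover $Y$ is terminal with trivial canonical bundle. By Lemma \ref{basic}(2), we may assume that $X$ is a resolution of $Y$ which is an isomorphism over the smooth locus.

Let $U$ consist of the smooth members of the linear system in Theorem \ref{totaro}(1). They avoid the singular points, and a general pencil gives (B). The kernel of $H_2(S_s)\to H_2(Y)$ is the orthogonal sum of $V_s$ and a constant Hodge structure coming from $H^2(X)$. The constant summand does not contribute to $\overline\nabla\lambda$, so Theorem \ref{totaro}(1) gives (A). This proves (1).

For (2), recall from \cite[\S6]{DK} that the group of harmonic $3$--gerbes is an extension of $H^4(X,\Z)$ by the torus $J(X)$. The Abel gerbe of a cycle lies over its Poincar\'e dual, and for a boundary it is the Abel--Jacobi invariant. Curvature of type $(2,2)$ means that the class in $H^4(X,\Z)$ is a Hodge class. Now apply (1) and Theorem \ref{totaro}(2).
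\end{proof}

\section{A $p$--adic Abel theorem}\label{s5}

Let $X$ and $B$ be smooth and projective over $\Z_p$, of relative dimensions $n=2m+1\geq3$ and $1$. Let $f\colon X\to B$ be a morphism which is smooth over a neighbourhood of a section $b_0$. A parameter $t$ along $b_0$ identifies its residue disc with $\DD=\{|t|<1\}$.

All fibres $Y_b$, $b\in\DD$, have the same reduction $\overline Y$, whose tube in $X$ is $\mathcal T=f^{-1}(\DD)$. By (P2), restriction from $\mathcal T$ identifies the cohomology of $\overline Y$ with the de Rham cohomology of each $Y_b$. This trivializes the Gauss--Manin connection on $\DD$.

Let $\xi$ be a horizontal section of $H^{2m}_\dR(Y_t)$ over $\DD$, defined over $\Q_p$. Let $\omega$ be a regular $n$--form on $X$. Write $\omega=dt\wedge\omega_t$ over $\DD$, and put
\begin{equation}\label{Phi}
\Phi(t)=\int_0^t\ip{\xi,\omega_t}\,dt .
\end{equation}
This is a power series converging on $\DD$.

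\begin{theorem}\label{abel}
Let $b,b'\in\DD(\overline\Q_p)$. Let $z$ and $z'$ be $m$--cycles with rational coefficients on $Y_b$ and $Y_{b'}$, with classes $\xi(b)$ and $\xi(b')$. Then $z-z'$ is homologically trivial on $X$. If it vanishes in $\Griff_m(X_{\overline\Q_p})\otimes\Q$, then $\Phi(b)=\Phi(b')$.
\end{theorem}

\begin{proof}
A class on $X$ restricts to a horizontal section, so its pairing with $\xi$ is constant. This gives the first assertion. For the second we may assume $b\ne b'$. We work over a finite extension $L$ of $\Q_p$, which we enlarge when necessary.

Let $H\subset H^n(X_{\bar L},\Q_p)$ consist of the classes that vanish on every smooth projective variety $D$ of dimension less than $n$ mapping to $X_{\bar L}$. It is stable under the Galois group. The quotient by $H$ embeds in a finite sum of groups $H^n(D)$, and $F^nH^n_\dR(D)=0$. By (P1), $\omega$ belongs to the de Rham realization of $H$.

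Apply (P4) to $z-z'$ and $Y=Y_b\sqcup Y_{b'}$. We obtain an extension
\begin{equation}\label{E}
0\to\Q_p(-m)\to E\to H\to0,
\end{equation}
which is a subquotient of $H^n(X,Y)$. By hypothesis $z-z'=\Gamma_*c$ in the rational Chow group, where $c$ is a divisor of degree zero on a smooth projective curve $C$ and $\Gamma$ is a correspondence. The components of $\Gamma$ have dimension $m+1<n$, so $\Gamma_*H^1(C)$ is orthogonal to $H$. By (P4), the extension \eqref{E} splits.

We now compute in rigid cohomology. Put
\[
M=H^n_\dR(X^{\mathrm{an}},\mathcal T\sqcup\mathcal T).
\]
By (P2), this is the cohomology of the special fibre of $X$ relative to $\overline Y\sqcup\overline Y$. For all $(t,t')\in\DD^2$, restriction gives, after extension of scalars, an isomorphism
\begin{equation}\label{restrict}
M\cong H^n_\dR(X,Y_t\sqcup Y_{t'}).
\end{equation}
A fixed element of $M$ gives a horizontal section on $\DD^2$, because it defines a class on the total space of this family of pairs.

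The Frobenius weights of $M$ are $2m$ and $2m+1$. The part of weight $2m$ is the image of the connecting map $\delta$ from $H^{2m}(\overline Y\sqcup\overline Y)$. Define a linear form $\rho$ on $M$ by requiring that it vanish in weight $2m+1$ and that
\[
\rho\bigl(\delta(y,y')\bigr)=\ip{\xi,y}-\ip{\xi,y'} .
\]
This is well defined, since classes from $X$ have $y=y'$.

The form $\omega$ vanishes on the fibres, so $(\omega,0)$ defines a class in $F^n$ of the right side of \eqref{restrict}. Let $x(t,t')$ be the corresponding element of $M$. The form $\omega$ is closed, and on the total spaces of the two families of fibres it restricts to $dt\wedge\omega_t$ and $dt'\wedge\omega_{t'}$. By the definition of the Gauss--Manin connection,
\[
dx=\pm\,\delta(\omega_t\,dt,\ \omega_{t'}\,dt').
\]
Interchanging the two copies of $\mathcal T$ commutes with Frobenius, changes the sign of $\rho$, and fixes $x(t,t)$. Hence $\rho(x(t,t))=0$, and therefore
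\begin{equation}\label{rhox}
\rho\bigl(x(b,b')\bigr)=\pm\bigl(\Phi(b)-\Phi(b')\bigr).
\end{equation}

By (P1), a splitting of \eqref{E} gives a retraction of the filtered Frobenius module of $E$ onto that of $\Q_p(-m)$. It commutes with Frobenius, so it is the map induced by $\rho$. It preserves the filtration, so it kills $F^n$, since $n>m$. Thus \eqref{rhox} vanishes.
\end{proof}

\section{Griffiths groups}\label{s6}

Let $\mathcal S\to B^\circ$ be a smooth projective family of connected complex surfaces with $p_g=1$ and non-constant periods. Let $f\colon X\to B$ be a smooth projective compactification of its $m$--fold fibre power, so that $Y_b=S_b^m$ for $b\in B^\circ$. We assume that $X$ has a holomorphic form $\omega\ne0$ of degree $2m+1$.

Let $\Omega$ be an algebraic local generator of $F^2H^2(S_b)$. As in the proof of Theorem \ref{inversion}, there is a real $(1,1)$--class at a general point which pairs non-trivially with $\nabla\Omega$. By Green's criterion, there is a rational one at a nearby point. So we can choose $b_0\in B^\circ$, an algebraic parameter $t$ at $b_0$, and a line bundle $\mathcal L$ on $S_{b_0}$ with
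\begin{equation}\label{simple}
\ip{c_1(\mathcal L),\nabla_t\Omega}\ne0 .
\end{equation}
We have $\omega_t=h\,\Omega^{\otimes m}$, where $h\neq0$ is a rational function on $B$, regular at $b_0$.

\subsection{An ordinary residue disc}
Choose a finitely generated ring $\mathcal A\subset\CC$, smooth over $\Z$, over which all these data are defined. After localizing $\mathcal A$ we may assume the following. The schemes $X$ and $B$ are smooth and projective, and $\omega$ is regular. Near the section $b_0$, the family $\mathcal S$ is smooth and $t$ is \'etale. Its Hodge and de Rham cohomology sheaves are free there, and the Hodge spectral sequence degenerates. The cup product on $H^2_\dR$ is perfect, $\Omega$ generates $F^2$, and \eqref{simple} is a unit.

\begin{lemma}\label{ordinary}
There are a prime $p$ and an embedding $\mathcal A\hookrightarrow\Z_p$ such that Frobenius acts non-trivially on $H^2(S_{b_0}\otimes\FF_p,\mathcal O)$.
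\end{lemma}

\begin{proof}
The argument is that of Ogus \cite{Og} for abelian surfaces. Specialize $\mathcal A$ to a number field, and let $S$ be the resulting specialization of $S_{b_0}$. Put $r=b_2(S)$ and choose a prime $\ell>2r$. Enlarge the field so that its Galois group acts trivially, modulo $\ell$, on the torsion-free quotient of $H^2(\overline S,\Z_\ell(1))$.

Consider a good place of degree one above $p$, and let $a\in\Z$ be the trace of Frobenius on $H^2$. By \cite{KM} it is also the crystalline trace, so modulo $p$ it is the trace on $H^2(\mathcal O)$. If the latter vanishes, then $a/p$ is an integer with $|a/p|\le r$ and $a/p\equiv r\bmod\ell$. Hence $a/p=r$.

If this happened at almost all places of degree one, Chebotarev's theorem would make the semisimplification of $H^2(\overline S,\Q_\ell(1))$ trivial. This contradicts the Hodge--Tate decomposition, since $p_g(S)=1$.

We have thus found a suitable homomorphism $\mathcal A\to\FF_p$. Lift a system of \'etale coordinates at this point to algebraically independent elements of $\Z_p$. Hensel's lemma then gives a homomorphism $\mathcal A\to\Z_p$. It is injective, because $\mathcal A$ is a domain algebraic over the ring generated by the coordinates.
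\end{proof}

From now on all data are taken over $\Z_p$. Let $\lambda$ be the horizontal section of $H^2_\dR(S_t)$ on $\DD$ with $\lambda(0)=c_1(\mathcal L)$. Put
\[
u=\ip{\lambda,\Omega}\in\Q_p[[t]].
\]
Let $W=W(\overline\FF_p)$ and $K=W[1/p]$, and write $\mathcal H=H^2_\dR(\mathcal S/W[[t]])$. The next lemma is the part of the theory of canonical coordinates \cite{DeC,Ka} that we need.

\begin{lemma}\label{coordinate}
There are a horizontal section $e\in\mathcal H$ and a series $q\in1+tW[[t]]$ such that $u_0=\ip{e,\Omega}$ is a unit, $W[[t]]=W[[q-1]]$, and
\[
u=u_0\log q .
\]
\end{lemma}

\begin{proof}
Let $\sigma$ be the Frobenius lift with $\sigma(t)=t^p$, and let $\varphi$ be the corresponding $\sigma$--linear Frobenius of $\mathcal H$. We have
\[
\varphi(F^1)\subset p\mathcal H,\qquad
\nabla_t\varphi=pt^{p-1}\varphi\nabla_t,\qquad
\ip{\varphi x,\varphi y}=p^2\sigma\ip{x,y}.
\]
By Lemma \ref{ordinary} and \cite[Theorem 4.1]{Ka}, the unit root subcrystal of $\mathcal H$ has rank one and is complementary to $F^1$. Over $W[[t]]$ it has a horizontal generator $e$ with $\varphi e=e$. Since $F^1=\Omega^\perp$ and the pairing is perfect, $u_0$ is a unit.

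We have $\varphi\lambda=p\lambda$, because both sides are horizontal and they agree at $t=0$. The formula for the pairing shows that the constants $\ip{e,e}$ and $\ip{e,\lambda}$ vanish. Put $Q=e^\perp\cap F^1$. Then $e^\perp=W[[t]]e\oplus Q$, and
\[
\lambda=\tau e+v,\qquad \tau=u/u_0,\quad v\in Q\otimes K[[t]].
\]
Since $c_1(\mathcal L)$ is integral and lies in $F^1$, we have $\tau(0)=0$, and $v(0)$ is integral.

The map $\varphi$ preserves $e^\perp$ and is divisible by $p$ on $Q$. Write $\varphi x=p\,(a(x)e+\varphi_1x)$ for $x\in Q$, with $\sigma$--linear maps $a\colon Q\to W[[t]]$ and $\varphi_1\colon Q\to Q$. The equation $\varphi\lambda=p\lambda$ becomes
\[
v=\varphi_1v,\qquad p\tau-\sigma(\tau)=p\,a(v).
\]
If $v$ is integral modulo $t^j$, the first equation makes it integral modulo $t^{pj}$. Hence $v\in Q$, and so $\sigma(\tau)-p\tau\in ptW[[t]]$. By Dwork's lemma, $q=\exp\tau$ has integral coefficients. Finally $q'(0)=u'(0)/u_0(0)$ is a unit, because \eqref{simple} is.
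\end{proof}

\subsection{The tower of cycles}
For a root of unity $\zeta$ of $p$--power order, let $b_\zeta\in\DD$ be the point with $q(b_\zeta)=\zeta$. It is a zero of $u$, and is therefore algebraic over $\Q_p$. The inertia group of $\Q_p$ fixes the coefficients of $q$, so that
\begin{equation}\label{inertia}
\iota(b_\zeta)=b_{\iota(\zeta)}\qquad\text{for $\iota$ in the inertia group.}
\end{equation}

At $b_\zeta$ the class $\lambda$ lies in $F^1$. By (P3) it is the class of a divisor $D_\zeta$ with rational coefficients on $S_{b_\zeta}$. For $D_1$ we take a divisor of $\mathcal L$, defined over $\Q_p$. Put
\[
z_\zeta=D_\zeta\times\dots\times D_\zeta\subset Y_{b_\zeta}.
\]
This $m$--cycle has class $\xi(b_\zeta)$, where $\xi=\lambda^{\otimes m}$. Since $\ip{\xi,\omega_t}=hu^m$, the function \eqref{Phi} is
\begin{equation}\label{g}
\Phi=\int_1^q(\log q)^m\,g\,\frac{dq}{q},\qquad
g=\frac{h\,u_0^m}{(u/u_0)'}\in W[[q-1]].
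\end{equation}
The prime denotes $d/dt$; note that $(u/u_0)'=q'/q$ is a unit. We now regard $\Phi$ as a function of $q$.

\begin{lemma}\label{measure}
Let $g\in W[[q-1]]$ be arbitrary, and define $\Phi$ by the integral in \eqref{g}. Suppose that $\Phi(\zeta^a)=\Phi(\zeta)$ for all $\zeta$ and all $a$ in an open subgroup $\Delta\subset\Z_p^\times$. Then $g$ is constant.
\end{lemma}

\begin{proof}
By Mahler's theorem there is a $W$--valued measure $\nu$ on $\Z_p$ with $g=\int q^x\,d\nu(x)$. For $x\ne0$, integration by parts and $\log\zeta=0$ give
\[
\int_1^\zeta(\log q)^mq^x\,\frac{dq}{q}=(-1)^m\,m!\,\frac{\zeta^x-1}{x^{m+1}} .
\]
For $x=0$ the left side is zero, and the right side vanishes for all small $x\neq0$.

The expansion $q^x=\sum_j\binom xj(q-1)^j$ converges on closed subdiscs, uniformly in $x$. Taking primitives is continuous on the analytic functions of the open disc. We may therefore interchange the two integrations, and obtain
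\[
\Phi(\zeta)=(-1)^m\,m!\int_{x\neq0}(\zeta^x-1)\,x^{-m-1}\,d\nu(x).
\]
The functions $\zeta^x-1$ span the locally constant functions that vanish at $0$. So the hypothesis says that $\nu'=x^{-m-1}\nu$ is invariant under $\Delta$ on the compact open subsets of $\Z_p\setminus\{0\}$.

Let $x_0\ne0$, and put $C_j=x_0(1+p^j\Z_p)$, with $j\geq1$ so large that $1+p^j\Z_p\subset\Delta$. Invariance gives $\nu'(C_j)=p^i\nu'(C_{j+i})$ for all $i$. But $|\nu'(C_{j+i})|\le|x_0|^{-m-1}$, so $\nu'(C_j)=0$. Thus $\nu$ is supported at $0$, and $g$ is constant.
\end{proof}

\subsection{The Rank theorem}
We first give some examples of varieties that satisfy our assumptions.

\begin{example}
Let $X$ be a smooth hypersurface of bidegree $(d,4)$ in $\PP^1\times\PP^3$, with $d\ge2$. Then $p_g(X)=d-1$. The only remaining assumption is that the pencil of quartics is not isotrivial.
\end{example}

\begin{example}
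Let $X$ be the product of any elliptic curve with any non-isotrivial elliptic surface having $p_g>0$. The fibres are abelian surfaces with non-constant periods.
\end{example}

\begin{example}
Let $E_b$ be a non-isotrivial family of elliptic curves over any curve. Take $S_b=E_b\times E_b$, or $S_b=E_b\times E$ with $E$ fixed. Over a modular curve, the varieties $X$ are the Kuga--Sato varieties and their generalizations in \cite{BDP}.
\end{example}

\begin{example}
For an arbitrary family $\mathcal S$ as above, the line bundle $f_*\omega_{X/B}$ has degree at least $m\delta$, where $\delta>0$ is the integral of the Chern form of the Hodge metric on $H^{2,0}(S_b)$ \cite{Kaw}. So $p_g(X)>0$ holds for all $m$ if $B$ is irrational, and for all large $m$ if $B=\PP^1$. The fibres may be of general type.
\end{example}

\begin{theorem}[Rank theorem]\label{rank}
Let $X\to B$ be a smooth projective compactification of the $m$--fold fibre power of a family of surfaces with $p_g=1$ and non-constant periods. If $p_g(X)>0$, then $\Griff_m(X)\otimes\Q$ has infinite dimension.
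\end{theorem}

\begin{proof}
Griffiths groups do not change under extensions of algebraically closed fields. By passing through an algebraic closure of the fraction field of $\mathcal A$, we may replace $\CC$ by $\overline\Q_p$.

The cycles $z_\zeta-z_1$ are homologically trivial by Theorem \ref{abel}. Suppose that their classes span a space of finite dimension. Every cycle is defined over a finite extension of $\Q_p$, so an open subgroup $I$ of the inertia group fixes this space pointwise. For $\iota\in I$, the cycle $\iota(z_\zeta)-z_\zeta$ then vanishes in $\Griff_m\otimes\Q$.

By \eqref{inertia}, $\iota(z_\zeta)$ lies over $b_{\iota(\zeta)}$. Its class is $\xi(b_{\iota(\zeta)})$, since $\xi$ is defined over $\Q_p$. Theorem \ref{abel} gives $\Phi(\iota(\zeta))=\Phi(\zeta)$. The cyclotomic character maps $I$ onto an open subgroup of $\Z_p^\times$. So $g$ is a constant $c$ by Lemma \ref{measure}. By \eqref{g}, this means that
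\begin{equation}\label{relation}
c\,(u'u_0-uu_0')=h\,u_0^{m+2},\qquad u=\ip{\lambda,\Omega},\quad u_0=\ip{e,\Omega}.
\end{equation}

This is an identity of formal power series. The Gauss--Manin connection is defined over the fraction field of $\mathcal A$, and a formal horizontal section is determined by its value at $0$. Embed the field generated over $\mathcal A$ by $c$ and the coordinates of $e(0)$ into $\CC$, extending the inclusion $\mathcal A\subset\CC$. Then \eqref{relation} holds near $b_0$ on the complex curve $B$, for two flat sections $\lambda$ and $e$ with $u_0(b_0)\ne0$. The lemma below shows that this is impossible.
\end{proof}

\begin{lemma}\label{monodromy}
There are no $\lambda,e\in H^2(S_{b_0},\CC)$ and $c\in\CC$ with $u_0(b_0)\ne0$ which satisfy \eqref{relation} near $b_0$.
\end{lemma}

\begin{proof}
Let $G$ be the identity component of the Zariski closure of the monodromy group on $H^2(S_{b_0},\CC)$. For $t$ near $0$, let $\ell(t)$ be the line spanned by $\Omega(t)$ in this space. We use the standard fact that the orbit $Z=G\ell(0)$ is a projective variety containing all the $\ell(t)$.

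Here is the reason. After a finite \'etale base change, $G$ is the whole Zariski closure. It is reductive by the semisimplicity theorem, so it is the pointwise stabilizer of its tensor invariants. By the theorem of the fixed part, these invariants form constant Hodge structures \cite[II, \S4]{DeH}. Hence the Hodge cocharacters $w_t$ normalize $G$ and agree modulo $G$. They form a continuous family of cocharacters of the reductive group $G'=G\cdot w_0(\CC^\times)$, so they are conjugate in $G'$. Thus $\ell(t)\in G'\ell(0)=Z$. The stabilizer of $\ell(0)$ in $G'$ contains the parabolic subgroup attached to $w_0$, so $Z$ is projective.

Suppose that \eqref{relation} holds. Then $c\ne0$, since $h\ne0$. The data $h$, $t$ and $\Omega$ are rational on $B$. By analytic continuation, \eqref{relation} holds for $(\gamma\lambda,\gamma e)$ whenever $\gamma$ is in the monodromy group. This is a Zariski closed condition on $\gamma$, so it holds for all $\gamma\in G$.

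The span of the lines $\ell(t)$ is stable under monodromy, and so under $G$. The form $\ip{e,\cdot}$ is non-zero on this span. Hence $u_0^\gamma=\ip{\gamma e,\Omega}$ is not identically zero for any $\gamma\in G$. Putting $u^\gamma=\ip{\gamma\lambda,\Omega}$, we obtain
\[
c\,(u^\gamma/u_0^\gamma)'=h\,(u_0^\gamma)^m .
\]
The right side is holomorphic at $t=0$. Therefore $u^\gamma/u_0^\gamma$ has no pole there, for any $\gamma\in G$.

On the other hand, consider the rational function $r=\ip{\lambda,\cdot}/\ip{e,\cdot}$ on $Z$. It is not constant, because $(u/u_0)'\ne0$. Since $Z$ is smooth and projective, there is a point $x\in Z$ at which $1/r$ is regular and zero. Choose $\gamma\in G$ with $\gamma^{-1}\ell(0)=x$. As $G$ preserves the cup product,
\[
u^\gamma/u_0^\gamma=r\bigl(\gamma^{-1}\ell(t)\bigr).
\]
This function has a pole at $t=0$, which is a contradiction.
\end{proof}

\begin{corollary}
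Let $X$ be a smooth complex projective threefold with $\kappa(X)=1$ and $p_g(X)>0$. Suppose that its Iitaka fibration is not birationally isotrivial. Then $A(X)$ is a proper dense subgroup of $J(X)$, and $\Griff_1(X)$ has infinite rank.
\end{corollary}

\begin{proof}
Density is a birational invariant by Lemma \ref{basic}(2). So is the Griffiths group of a threefold, by the blow-up formula. We may therefore assume that the Iitaka fibration is a morphism.

Its general fibre has Kodaira dimension zero, and has a non-zero $2$--form because $p_g(X)>0$. It is thus birational to a K3 or abelian surface. The periods are not constant, by the local Torelli theorem. The assertions follow from Section \ref{s2} and Theorems \ref{inversion} and \ref{rank}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bei} A. Beilinson, \emph{On the crystalline period map}, Camb. J. Math. 1 (2013).

\bibitem{Ber} P. Berthelot, \emph{Finitude et puret\'e cohomologique en cohomologie rigide}, Invent. Math. 128 (1997).

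\bibitem{BO} P. Berthelot and A. Ogus, \emph{$F$-isocrystals and de Rham cohomology I}, Invent. Math. 72 (1983).

\bibitem{BDP} M. Bertolini, H. Darmon and K. Prasanna, \emph{Generalized Heegner cycles and $p$-adic Rankin $L$-series}, Duke Math. J. 162 (2013).

\bibitem{Be} A. Besser, \emph{CM cycles over Shimura curves}, J. Algebraic Geom. 4 (1995).

\bibitem{Bu} A. Burungale, \emph{On the non-triviality of the $p$-adic Abel--Jacobi image of generalised Heegner cycles modulo $p$, II: Shimura curves}, arXiv:1504.02342.

\bibitem{CH} F. Castella and M.-L. Hsieh, \emph{Heegner cycles and $p$-adic $L$-functions}, Math. Ann. 370 (2018).

\bibitem{CL} X. Chen and J. D. Lewis, \emph{Dynamics of special points on intermediate Jacobians}, arXiv:1304.0280.

\bibitem{Cl} H. Clemens, \emph{Homological equivalence, modulo algebraic equivalence, is not finitely generated}, Publ. Math. IH\'ES 58 (1983).

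\bibitem{DN} F. D\'eglise and W. Nizio{\l}, \emph{On $p$-adic absolute Hodge cohomology and syntomic coefficients, I}, Comment. Math. Helv. 93 (2018).

\bibitem{DeH} P. Deligne, \emph{Th\'eorie de Hodge II, III}, Publ. Math. IH\'ES 40 (1971) and 44 (1974).

\bibitem{DeC} P. Deligne (with L. Illusie), \emph{Cristaux ordinaires et coordonn\'ees canoniques}, in Lecture Notes in Math. 868, Springer, 1981.

\bibitem{DK} J. L. Dupont and F. W. Kamber, \emph{A generalization of Abel's Theorem and the Abel--Jacobi map}, Illinois J. Math. 55 (2011).

\bibitem{Fa} G. Faltings, \emph{Crystalline cohomology and $p$-adic Galois-representations}, in Algebraic Analysis, Geometry, and Number Theory, Johns Hopkins Univ. Press, 1989.

\bibitem{Ja} U. Jannsen, \emph{Mixed Motives and Algebraic K-Theory}, Lecture Notes in Math. 1400, Springer, 1990.

\bibitem{Ka} N. Katz, \emph{Travaux de Dwork}, S\'eminaire Bourbaki, expos\'e 409, Lecture Notes in Math. 317, Springer, 1973.

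\bibitem{KM} N. Katz and W. Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. 23 (1974).

\bibitem{Kaw} Y. Kawamata, \emph{Kodaira dimension of algebraic fiber spaces over curves}, Invent. Math. 66 (1982).

\bibitem{Li} D. T.-B. G. Lilienfeldt, \emph{Heegner cycles in Griffiths groups of Kuga--Sato varieties}, arXiv:2107.06731.

\bibitem{MP} D. Maulik and B. Poonen, \emph{N\'eron--Severi groups under specialization}, Duke Math. J. 161 (2012).

\bibitem{No} M. V. Nori, \emph{Cycles on the generic abelian threefold}, Proc. Indian Acad. Sci. Math. Sci. 99 (1989).

\bibitem{Og} A. Ogus, \emph{Hodge cycles and crystalline cohomology}, in Lecture Notes in Math. 900, Springer, 1982.

\bibitem{Schn} C. Schnell, \emph{Primitive cohomology and the tube mapping}, Math. Z. 268 (2011).

\bibitem{Scho} C. Schoen, \emph{Complex multiplication cycles on elliptic modular threefolds}, Duke Math. J. 53 (1986).

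\bibitem{SS} A. Shnidman and N. Sweeting, \emph{Nonvanishing of modified diagonal classes via semistable reduction}, arXiv:2612.00336.

\bibitem{To} B. Totaro, \emph{The integral Hodge conjecture for $3$-folds of Kodaira dimension zero}, J. Inst. Math. Jussieu 20 (2021); arXiv:1907.08670.

\bibitem{V00} C. Voisin, \emph{The Griffiths group of a general Calabi--Yau threefold is not finitely generated}, Duke Math. J. 102 (2000).

\bibitem{Vbook} C. Voisin, \emph{Hodge Theory and Complex Algebraic Geometry II}, Cambridge Univ. Press, 2003.

\bibitem{V06} C. Voisin, \emph{On integral Hodge classes on uniruled or Calabi--Yau threefolds}, Adv. Stud. Pure Math. 45 (2006).

\bibitem{Zhang} Y. Zhang, \emph{Topological Abel--Jacobi map and mixed Hodge structures}, arXiv:2109.05717.

\bibitem{Zhao} X. Zhao, \emph{Topological Abel--Jacobi mapping and Jacobi inversion}, Ph.D. thesis, University of Michigan, 2015.

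\end{thebibliography}

\end{document}
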